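\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remk}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\begin{document}

\title[Selection of the transition gauge]{Almost sure selection of the transition gauge by vanishing viscosity in forward-backward parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the vanishing viscosity limit of $u_t=\Delta(\sigma(u)+\eps u_t)$, with $\sigma$ of cubic type, for smooth initial data that enter the backward phase, in any space dimension. For almost every datum $u_0$ given by a random Fourier series, of arbitrarily high finite smoothness, the whole family of solutions converges. The limit is a mixture of the two forward phases with volume fraction $\Theta(u_0(x))$. The function $\Theta$ depends on $\sigma$ alone and is computed from one orbit of a mean-field equation. Noise of size $\eps^\gamma$ added to a given smooth datum selects the same law, for every $\gamma>0$. In contrast, for a residual set of $C^\infty$ data entering the backward phase, the family has a continuum of limit points. The results are global in time for data with values in the phase transition range, and local in time for all other data.
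\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the forward-backward equation
\begin{equation}\label{fb}
u_t=\Delta\sigma(u)
\end{equation}
and the limit as $\eps\to0$ of its viscous, or pseudoparabolic, regularization
\begin{equation}\label{visc}
u^\eps_t=\Delta v^\eps,\quad v^\eps=\sigma(u^\eps)+\eps u^\eps_t\quad\mbox{in }\Omega\times(0,\infty),\qquad u^\eps(\cdot,0)=u_0^\eps .
\end{equation}
Here $\Omega\subset\R^d$, $d\ge1$, is a bounded smooth domain. On $\partial\Omega$ we impose either
\[
\mbox{(N)}\quad \partial v^\eps/\partial\mathbf n=0\qquad\mbox{or}\qquad\mbox{(D)}\quad v^\eps=0 .
\]
In case (D) it is always understood that $\sigma(0)=0$ and that all initial data vanish on $\partial\Omega$. We assume that, for some $s_1<s_2$,
\begin{equation}\label{flux}
\left\{\begin{array}{l}
\mbox{$\sigma$ is locally Lipschitz on $\R$ and $\sigma(\pm\infty)=\pm\infty$,}\\
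\mbox{$\sigma$ is strictly increasing on $(-\infty,s_1]$ and on $[s_2,\infty)$,}\\
\mbox{$\sigma\in C^\infty(s_1,s_2)$ and $\sigma'<0$ in $(s_1,s_2)$.}
\end{array}\right.
\end{equation}
The two half-lines are the \emph{forward phases}, and $(s_1,s_2)$ is the \emph{backward phase}. Put $A=\sigma(s_2)$ and $B=\sigma(s_1)$. Define $s_1^*<s_1$ and $s_2^*>s_2$ by $\sigma(s_1^*)=A$ and $\sigma(s_2^*)=B$. We call $(s_1^*,s_2^*)$ the \emph{phase transition range}. The standard examples are the three-piece linear flux of H\"ollig \cite{Ho} and the cubic $s^3-s$. For the cubic, the phase transition range is $|s|<2/\sqrt3$, which contains the whole interval $[-1,1]$ between the two wells.

When $d=1$, the substitution $u=U_x$ turns (\ref{fb}) with (D) into the Neumann problem for $U_t=(\sigma(U_x))_x$. This problem has infinitely many Lipschitz solutions as soon as the datum enters the backward phase \cite{Ho,Zh}. Kim and Yan \cite{KY} constructed such solutions using only the forward phases. They introduced the \emph{transition gauge}, which measures the volume fraction of the right-hand phase. The gauge of their solutions is close to a constant, but that constant is computed from an auxiliary monotone modification of $\sigma$ which can be chosen freely. The question remains which gauge, if any, the underlying physics selects.

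Problem (\ref{visc}) is the standard setting for this question. Novick-Cohen and Pego \cite{NP} showed that it is well posed. Plotnikov \cite{Pl} proved, under a nondegeneracy condition on $\sigma$, that subsequences generate Young measures carried by the three branches of $\sigma^{-1}$. These measures obey entropy inequalities which encode hysteresis; see also \cite{EP,V}. This theory does not determine the weights of the branches, and the entropy inequalities do not give uniqueness when the backward phase is present \cite{Te}. The known uniqueness and convergence theorems, such as \cite{MTT,ST} and the lattice result \cite{HH}, concern data that avoid the backward phase by jumping across an interface. A recent account is given in \cite{HJ}. A continuous datum that meets both forward phases must, however, cross the backward one. For general data entering the backward phase, we know of no earlier result that decides whether $u^\eps$ converges or identifies the limit. The invasion of a constant unstable state is studied by formal asymptotics in \cite{CK}. For the fourth order regularization of the Perona--Malik equation, compactness and sensitive dependence on the data were recently proved in \cite{CFP}, where uniqueness of the limit is left open.

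We show that the answer is positive in the sense of measure and negative in the sense of category. For almost every datum $u_0$, the whole family $u^\eps$ converges to the unique solution of a forward parabolic problem in which the gauge is $\Theta(u_0(x))$. The function $\Theta$ is independent of the dimension, the domain, and the smoothness, size and law of the random part of the datum. For a residual set of $C^\infty$ data, on the other hand, a continuum of gauges occurs along subsequences. For the two standard fluxes, every gauge allowed by conservation of mass, with $A<v<B$ initially, occurs. So even among $C^\infty$ data the exceptional set cannot be removed.

The mechanism is as follows. Near a point where $u_0\in(s_1,s_2)$, high frequencies grow to size one in a time of order $\eps|\log\eps|$. The growth rate increases with the frequency and saturates, while the Fourier coefficients of the datum decay like a power. As a result, the dominant wavelength is smaller than the interaction length $\sqrt\eps$ by a factor $|\log\eps|^{1/2}$. This small separation of scales is enough for a law of large numbers. It reduces the initial layer to a mean-field ordinary differential equation started from an infinitesimal Gaussian perturbation.

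The long-time behavior of that mean-field equation has been studied in \cite{BS,HMNW,PP}. The picture of a Gaussian linear stage followed by a deterministic nonlinear stage goes back at least to Suzuki \cite{Su}. Rigorous results in this spirit are \cite{MW} for the Cahn--Hilliard equation and \cite{HLR} for the Allen--Cahn equation. Our use of a high order approximate solution to follow an instability is modeled on Grenier \cite{Gr}. Unlike \cite{KY}, we do not include convection or reaction terms.

Section \ref{sec:main} states the results, and Section \ref{sec:orbit} constructs $\Theta$. Section \ref{sec:absorb} reduces convergence to a description of the initial layer, which is stated as Lemma \ref{lem:layer}. The two theorems are deduced from this lemma in Sections \ref{sec:random} and \ref{sec:baire}. The lemma itself is proved in Section \ref{sec:layer}, after two estimates in Section \ref{sec:tech}.

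We write $\Omega_T=\Omega\times(0,T)$, $|E|$ for Lebesgue measure, and $\|\cdot\|$ for the supremum norm. The space $V$ is $H^1(\Omega)$ in case (N) and $H^1_0(\Omega)$ in case (D). Positive constants $c,C$ may change from line to line, also in exponents, and never depend on $\eps$. The notation $X\asymp Y$ means $cY\le X\le CY$.

\section{Main results}\label{sec:main}

Let $s^-\colon(-\infty,B]\to(-\infty,s_1]$ and $s^+\colon[A,\infty)\to[s_2,\infty)$ be the inverses of $\sigma$ on the forward phases.

\begin{defn}\label{def:sol}
Let $u_0\in C(\bar\Omega)$, and let $\theta\colon\Omega\to[0,1]$ be measurable. A pair $(u,v)$ of bounded functions on $\Omega_T$ is a \emph{two-phase solution with datum $u_0$ and gauge $\theta$} if $v\in L^2(0,T;V)$, $v\le B$ where $\theta<1$, $v\ge A$ where $\theta>0$, and
\begin{equation}\label{limit}
u=(1-\theta(x))\,s^-(v)+\theta(x)\,s^+(v),\qquad u_t=\Delta v,\qquad u(\cdot,0)=u_0 .
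\end{equation}
The last two equations hold in $V'$, with $\langle\Delta v,\zeta\rangle=-\int_\Omega\nabla v\cdot\nabla\zeta$.
\end{defn}

There is at most one such pair. Indeed, two of them satisfy
\[
\int_{\Omega_T}(u-\tilde u)(v-\tilde v)=-\frac12\int_\Omega\Big|\nabla\int_0^T(v-\tilde v)\,dt\Big|^2\le0,
\]
and $s^\pm$ are strictly increasing.

Lemma \ref{lem:absorb} assigns to each $u_0\in C(\bar\Omega)$ a time $T_*=T_*(u_0)>0$, with
\begin{equation}\label{global}
T_*=\infty\quad\mbox{if } s_1^*<u_0<s_2^*\mbox{ on }\bar\Omega .
\end{equation}
Let $u_0^\eps\to u_0$ uniformly. We say that $u^\eps$ \emph{converges with gauge $\theta$} if, for every $T<T_*$, the solution $(u,v)$ of Definition \ref{def:sol} exists and
\begin{equation}\label{conv}
\left\{\begin{array}{ll}
v^\eps\to v,\quad\sigma(u^\eps)\to v&\mbox{in }L^2(\Omega_T),\\
\zeta(u^\eps)\overset{*}{\rightharpoonup}(1-\theta)\zeta(s^-(v))+\theta\zeta(s^+(v))&\mbox{in }L^\infty(\Omega_T),\ \forall\zeta\in C(\R).
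\end{array}\right.
\end{equation}
In particular $u^\eps\rightharpoonup u$, and the Young measure gives no weight to the backward phase.

\subsection{The gauge function}
For $m\in(s_1,s_2)$ put
\[
a=-\sigma'(m),\qquad F(w)=\frac{\sigma(m)-\sigma(m+w)}{a}.
\]
Throughout, $\mu$ denotes either the standard Gaussian law $\cN$ or a compactly supported probability measure on $\R$ with mean zero. Consider the following problem for $W(z,\tau)$, $(z,\tau)\in\R^2$:
\begin{equation}\label{mf}
\left\{\begin{array}{l}
\partial_\tau W=F(W)-q(\tau),\qquad q(\tau)=\displaystyle\int F(W(z,\tau))\,\mu(dz),\\[2mm]
e^{-\tau}W(z,\tau)\to z\quad\mbox{and}\quad q(\tau)=O(e^{2\tau})\quad\mbox{as }\tau\to-\infty .
\end{array}\right.
\end{equation}

\begin{pro}\label{pro:orbit}
Problem (\ref{mf}) has a unique bounded continuous solution. There is a number $z_*=z_*(m,\mu)\in\R$ such that $m+W(z,\tau)$ eventually stays above $s_2$ if $z>z_*$, and eventually stays below $s_1$ if $z<z_*$. This number is continuous in $m$.
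\end{pro}

The \emph{gauge function} of $\sigma$ is
\begin{equation}\label{Theta}
\Theta(m)=\frac1{\sqrt{2\pi}}\int_{z_*(m,\cN)}^\infty e^{-z^2/2}\,dz\in(0,1)\qquad(s_1<m<s_2),
\end{equation}
with $\Theta=0$ on $(-\infty,s_1]$ and $\Theta=1$ on $[s_2,\infty)$.

\subsection{Convergence for almost every datum}
Fix any $\beta>0$ and coefficients $c_j\asymp(1+|j|)^{-d/2-\beta}$, $j\in\Z^d$. Let
\begin{equation}\label{series}
g(x)=\sum_{j\in\Z^d}c_j\,\xi_j(x),\qquad \xi_j(x)=X_j\cos(j\cdot x)+Y_j\sin(j\cdot x).
\end{equation}
The variables $X_j,Y_j$ are independent, with mean zero and variance one. They are uniformly subgaussian: $\mathbb Ee^{tX_j},\mathbb Ee^{tY_j}\le e^{Ct^2}$ for all $t\in\R$. Gaussian variables and random signs are examples. Almost surely $g\in C^p$ for every integer $p<\beta$.

\begin{thm}\label{thm:as}
Let $f,\phi\in C^\infty(\bar\Omega)$ with $\phi>0$ in $\Omega$, let $\gamma\ge0$, and let
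\[
u_0^\eps=f+\eps^\gamma\phi g,\qquad u_0=\lim_{\eps\to0}u_0^\eps .
\]
If $\gamma>0$, assume that $|\{f=s_1\}\cup\{f=s_2\}|=0$. Then, almost surely, the whole family $u^\eps$ converges as $\eps\to0$ with gauge $\theta(x)=\Theta(u_0(x))$.
\end{thm}

For $\gamma=0$ the datum does not depend on $\eps$. With Gaussian coefficients, $\phi=1$ and $\bar\Omega\subset(0,2\pi)^d$, its law charges every nonempty open subset of $C^p(\bar\Omega)$, $p<\beta$. For $\gamma>0$ the limit is deterministic and depends only on $f$. In the setting of \cite{KY} we obtain the following.

\begin{cor}\label{cor:1d}
In Theorem \ref{thm:as} take $\Omega=(0,1)$, condition {\rm(D)}, $s_1>0$ and $\gamma=0$. Let $U_0'=u_0$, and let $U^\eps$ solve
\[
U^\eps_t=(\sigma(U^\eps_x)+\eps U^\eps_{xt})_x,\qquad U^\eps_x=0\mbox{ on }\partial\Omega,\qquad U^\eps(\cdot,0)=U_0 .
\]
Almost surely, the following holds for every $T<T_*$. The family $U^\eps$ converges uniformly on $\Omega_T$ to a function $U$, and
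\[
\frac{U_x-s^-(v)}{s^+(v)-s^-(v)}=\Theta(U_0'(x))\quad\mbox{a.e. in }\{s_1<U_0'<s_2\}\times(0,T).
\]
If this set is not empty, then $U$ is not a weak solution of $U_t=(\sigma(U_x))_x$.
\end{cor}

The quotient above is the quantity whose average defines the transition gauge in \cite{KY}. Thus viscosity selects a gauge, but it selects none of the Lipschitz solutions.

\subsection{Divergence for a residual set of data}
For $m\in(s_1,s_2)$ and $\theta\in(0,1)$ put
\[
H(D)=\sigma(m-\theta D)-\sigma(m+(1-\theta)D),\qquad D_0=\max\Big\{\frac{m-s_1}\theta,\frac{s_2-m}{1-\theta}\Big\}.
\]
Let $J(m)$ be the set of $\theta$ for which $H>0$ on $(0,D_0]$. It contains $(m-s_1)/(s_2-s_1)$. Since $H(D)>0$ automatically for $0<D\le\min\{m-s_1,s_2-m\}$, the condition $\theta\in J(m)$ is open in $(m,\theta)\in(s_1,s_2)\times(0,1)$. We set $J(m)=\{0\}$ for $m\le s_1$ and $J(m)=\{1\}$ for $m\ge s_2$.

\begin{thm}\label{thm:baire}
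Let $p\in\{0,1,\dots,\infty\}$, and let $\mathcal X$ be the space of initial data of class $C^p(\bar\Omega)$. There is a residual set $\mathcal R\subset\mathcal X$ with the following property. If $u_0^\eps=u_0\in\mathcal R$ and $\theta$ is any measurable function with $\theta(x)\in J(u_0(x))$ a.e., then $u^\eps$ converges with gauge $\theta$ along some sequence $\eps_n\to0$.

If moreover $u_0$ takes a value in $(s_1,s_2)$, then $u^\eps$ has a continuum of weak limit points on $\Omega_T$, for every $T<T_*$.
\end{thm}

\begin{remk}
For the cubic flux $H(D)/D$ is concave, and for the three-piece linear flux $H$ is concave. In both cases $H$ has exactly one positive zero, and $\theta\in J(m)$ means that this zero exceeds $D_0$. Hence, for $s_1<m<s_2$,
\[
J(m)=\{\theta\,|\,m=(1-\theta)s^-(r)+\theta s^+(r)\mbox{ for some }r\in(A,B)\}.
\]
\end{remk}

\begin{remk}
If $u_0$ leaves the phase transition range, macroscopic phase boundaries may start to move after a positive time. The gauge then depends on $t$. We make no claim about that later stage.
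\end{remk}

\section{Construction of the gauge function}\label{sec:orbit}

The solutions of (\ref{visc}) and (\ref{mf}) that we consider stay in a compact interval independent of $\eps$; see Section \ref{ss:visc}. Changing $\sigma$ outside such an interval, we assume from now on that it has a global Lipschitz constant $\Lambda$. Then $N(w):=F(w)-w$ satisfies $N(0)=0$ and
\begin{equation}\label{N}
|N(w)-N(\tilde w)|\le C\min\{1,|w|+|\tilde w|\}\,|w-\tilde w| .
\end{equation}
We prove Proposition \ref{pro:orbit} together with the following bounds. For each $S$ there is $C$ such that, for $\tau\le S$, $M\ge1$ and $|z|,|\tilde z|\le M$,
\begin{equation}\label{Wbounds}
\begin{split}
|W(z,\tau)-e^\tau z|&\le CM^Ce^{2\tau},\\
|W(z,\tau)-W(\tilde z,\tau)|&\le CM^Ce^\tau|z-\tilde z| .
\end{split}
\end{equation}

\subsection{The orbit near $\tau=-\infty$}
For $\tau_0\le0$ let $\mathcal Q$ be the set of continuous $q$ on $(-\infty,\tau_0]$ with $[q]:=\sup e^{-3\tau/2}|q|\le1$. Constants in this subsection do not depend on $\tau_0$. For given $q\in\mathcal Q$, the differential equation and the limit in (\ref{mf}) say that $\zeta=e^{-\tau}W$ solves
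\begin{equation}\label{inteq}
\zeta(z,\tau)=z+\int_{-\infty}^\tau e^{-t}\big(N(e^t\zeta(z,t))-q(t)\big)\,dt .
\end{equation}
Let $|z|\le M$. On the half-line $e^\tau\le c/M$, with $c$ small, the right side is a contraction of the set $\{|\zeta|\le4M\}$. The solution satisfies
\begin{equation}\label{early}
|\zeta(z,\tau)-z|\le2+M/4\qquad(e^\tau\le c/M).
\end{equation}
The rest of $(-\infty,\tau_0]$ has length at most $C\log2M$, and $F$ is Lipschitz. So the solution extends to $\tau_0$ with $|\zeta|\le CM^C$. Since
\[
\int_{-\infty}^0\min\{1,CM^Ce^t\}\,dt\le C\log2M,
\]
inequality (\ref{N}) and Gronwall's lemma give, for two pairs $(z,q)$ and $(\tilde z,\tilde q)$,
\begin{equation}\label{zetalip}
|\zeta-\tilde\zeta|\le CM^C\big(|z-\tilde z|+[q-\tilde q]\big).
\end{equation}
Put $\mathcal Tq=\int N(e^\tau\zeta)\,d\mu$. All moments of $\mu$ are finite, so
\[
|\mathcal Tq|\le Ce^{2\tau},\qquad|\mathcal Tq-\mathcal T\tilde q|\le Ce^{2\tau}[q-\tilde q].
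\]
For very negative $\tau_0$, the map $\mathcal T$ therefore has a unique fixed point $q\in\mathcal Q$, and $q=O(e^{2\tau})$. Integrating (\ref{inteq}) in $z$ gives $\int W\,d\mu=0$. Hence $q=\int F(W)\,d\mu$, and (\ref{mf}) holds for $\tau\le\tau_0$.

Conversely, any bounded solution of (\ref{mf}) has constant mean, and this mean is zero. Its $q$ is then a fixed point of $\mathcal T$ for very negative $\tau_0$. This proves uniqueness.

\subsection{Continuation and the threshold}
The function $\Phi=m+W$ solves
\begin{equation}\label{Phi}
a\,\partial_\tau\Phi=\bar\sigma(\tau)-\sigma(\Phi),\qquad\bar\sigma=\int\sigma(\Phi)\,d\mu=\sigma(m)-aq .
\end{equation}
As long as $A\le\bar\sigma\le B$, each of the sets $[s_1^*,s_2^*]$, $(-\infty,s_1)$ and $(s_2,\infty)$ is invariant for this scalar equation. Taking $\tau_0$ very negative, we get $\Phi\in[s_1^*,s_2^*]$ for $\tau\le\tau_0$.

For $\tau\ge\tau_0$, solve (\ref{Phi}) in $C_b(\R)$ with $\bar\sigma$ truncated to $[A,B]$. Then $\Phi$ stays in $[s_1^*,s_2^*]$, so the truncation is inactive. This gives the global solution. The bounds (\ref{Wbounds}) follow from (\ref{inteq}), (\ref{zetalip}) and Gronwall's lemma on $[\tau_0,S]$.

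Trajectories of the scalar equation do not cross, so $\Phi$ is strictly increasing in $z$. Let $I^+$ be the set of $z$ with $\Phi(z,\tau)>s_2$ for some $\tau$. Let $I^-$ be the set of $z$ with $\Phi(z,\tau)<s_1$ for some $\tau$. If $z=M$ is large, (\ref{early}) gives $W\ge c/2$ at $\tau=\log(c/M)$. Now $F\ge F(c/2)>0$ on $[c/2,s_2-m]$ and $q(-\infty)=0$, so $z\in I^+$. Likewise $I^-\neq\emptyset$. Thus $I^\pm$ are disjoint open half-lines.

Suppose that $z<\tilde z$ lie in neither of them. Both trajectories stay in $[s_1,s_2]$, where $\sigma$ is strictly decreasing. Their distance is then increasing, and so its derivative is bounded below by a positive constant for $\tau\ge0$. This is impossible. Hence $I^-=(-\infty,z_*)$ and $I^+=(z_*,\infty)$ for some $z_*$.

Finally, the contractions above are locally uniform in $m$, so $\Phi(z,\tau)$ is continuous in $m$. The conditions $z\in I^\pm$ are therefore open in $m$, and $z_*$ is continuous. \qed

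\section{Absorbing phases and layer lemma}\label{sec:absorb}

\subsection{The viscous problem}\label{ss:visc}
Problem (\ref{visc}) can be written as
\begin{equation}\label{ode}
v^\eps-\eps\Delta v^\eps=\sigma(u^\eps),\qquad\eps u^\eps_t=v^\eps-\sigma(u^\eps).
\end{equation}
This is an ordinary differential equation in $C(\bar\Omega)$. As in \cite{NP}, every interval $[-M,M]\supset[s_1^*,s_2^*]$ is invariant, by the maximum principle, because $\sigma$ attains its extrema over it at the endpoints. Solutions are therefore global, bounded uniformly in $\eps$, and continuous in the datum for fixed $\eps$. The identity $\int\sigma(u^\eps)u^\eps_t=-\int(|\nabla v^\eps|^2+\eps|u_t^\eps|^2)$ gives
\begin{equation}\label{energy}
\int_0^\infty\!\!\int_\Omega\Big(|\nabla v^\eps|^2+\frac1\eps|v^\eps-\sigma(u^\eps)|^2\Big)\le C .
\end{equation}
Put $E^+(t)=\{u^\eps(\cdot,t)>s_2\}$ and $E^-(t)=\{u^\eps(\cdot,t)<s_1\}$. The next lemma localizes the invariant region argument of \cite{NP}.

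\begin{lem}\label{lem:absorb}
For each $u_0\in C(\bar\Omega)$ there is $T_*\in(0,\infty]$, satisfying (\ref{global}), such that the following holds on $[0,T_*)$ when $\eps$ and $\|u_0^\eps-u_0\|$ are small:
\begin{itemize}
\item[(a)] $v^\eps\le B$ on $\{u_0\le s_2\}$ and $v^\eps\ge A$ on $\{u_0\ge s_1\}$;
\item[(b)] the sets $E^\pm(t)$ increase with $t$.
\end{itemize}
\end{lem}

\begin{proof}
We drop the superscript $\eps$. Choose $c^-\in(s_1^*,s_1)$ and $c^+\in(s_2,s_2^*)$, with $c^-<u_0<c^+$ on $\bar\Omega$ if this is possible. Let $\Sigma^\pm=\{u_0=c^\pm\}$. We first show that (a) and (b) hold on any interval $[0,t_1]$ on which
\begin{equation}\label{wall}
v\le B\mbox{ on }\Sigma^+,\qquad v\ge A\mbox{ on }\Sigma^- .
\end{equation}
Let $O=\{u_0<c^+\}$ and $\omega(t)=\sup_O(u-s_2^*)_+$. Then $\omega(0)=0$, and $\sigma(u)\le B+\Lambda\omega$ on $O$. The function $(v-B-\Lambda\omega)_+\one_O$ belongs to $V$ by (\ref{wall}); in case (D), note that $0=\sigma(0)\le B$ if $O$ meets $\partial\Omega$. Testing the first equation of (\ref{ode}) with it gives $v\le B+\Lambda\omega$ on $O$. Hence $\eps u_t\le\Lambda\omega$ at the points of $O$ where $u>s_2^*$, and Gronwall's lemma gives $\omega=0$.

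So $v\le B$ on $\{u_0\le c^+\}$, and likewise $v\ge A$ on $\{u_0\ge c^-\}$. This gives (a). The second equation of (\ref{ode}) preserves $u<s_1$ on the first of these sets and $u>s_2$ on the second. Points with $u_0>c^+$ thus stay in $E^+$, points with $u_0<c^-$ stay in $E^-$, and (b) follows. If $\Sigma^\pm$ are both empty, we may take $T_*=\infty$.

It remains to prove (\ref{wall}) for a short time in general. Let
\[
\mathcal C^+=\{2u_0\ge s_2+c^+\},\qquad\mathcal C^-=\{2u_0\le s_1+c^-\},
\]
and let $M$ be a bound for $|\sigma(u)|$ independent of $\eps$. Choose $\psi\in C^2(\bar\Omega)$ with zero normal derivative such that $\psi>\sigma(u_0)$ on $\bar\Omega$, $\psi>M+1$ outside $\mathcal C^+$, and $\psi<B$ on $\Sigma^+$. Put $\bar v=\psi+(\Lambda\|\Delta\psi\|+1)t$.

Suppose that $\mathcal C^\pm\subset E^\pm(t)$ for $t<t_1$. We claim that $\sigma(u)<\bar v-\eps\Delta\psi$ for $t<t_1$. This is true at $t=0$, and it is always true outside $\mathcal C^+$. Up to a first time $t$ of contact, elliptic comparison gives $v\le\bar v$. At the contact point we thus have $u_t\le\Delta\psi$ and $u>s_2$. It follows that
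\[
\sigma(u(t))-\sigma(u(t-\delta))\le\Lambda\|\Delta\psi\|\delta+o(\delta)
\]
there, which is incompatible with contact from below. This proves the claim.

Consequently $v\le\bar v\le B$ on $\Sigma^+\times[0,t_1]$, provided that $t_1\le T_*$ and $T_*$ is small in terms of $\psi$. A symmetric barrier handles $\Sigma^-$. By (b), $\mathcal C^\pm\subset E^\pm(t_1)$, and by compactness this persists beyond $t_1$. The inclusions hold at $t=0$, so they and (\ref{wall}) hold up to $T_*$.
\end{proof}

\subsection{Passage to the limit}
From now on we write
\[
h=\sqrt\eps,\qquad\ell=\log(1/h),\qquad t_\eps=\eps\ell^2,\qquad E^\pm_\eps=E^\pm(t_\eps),
\]
and $\theta^+=\theta$, $\theta^-=1-\theta$.

\begin{pro}\label{pro:macro}
Let $\eps\to0$ along a sequence, and let $u_0^\eps\to u_0$ uniformly. Suppose that
\begin{equation}\label{fractions}
\liminf|E^\pm_\eps\cap Q|\ge\int_Q\theta^\pm\quad\mbox{for every dyadic cube }Q\subset\Omega .
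\end{equation}
Then $u^\eps$ converges with gauge $\theta$ along this sequence.
\end{pro}

\begin{proof}
The sets $E_\eps^\pm$ are disjoint. So (\ref{fractions}) gives $\chi^\eps:=\one_{E^+_\eps}\overset{*}{\rightharpoonup}\theta$ and $|\Omega\setminus(E_\eps^+\cup E_\eps^-)|\to0$. Extend $s^\pm$ to continuous strictly increasing functions on $\R$, and put $b(\chi,r)=(1-\chi)s^-(r)+\chi s^+(r)$.

Fix $T<T_*$. By Lemma \ref{lem:absorb}(b), $u^\eps=b(\chi^\eps,\sigma(u^\eps))$ on $(E_\eps^+\cup E_\eps^-)\times(t_\eps,T)$. With (\ref{energy}) this yields
\begin{equation}\label{const}
u^\eps-b(\chi^\eps,v^\eps)\to0\quad\mbox{in }L^2(\Omega_T).
\end{equation}
Also, $u^\eps_t$ is bounded in $L^2(0,T;V')$. Along a subsequence, therefore, $u^\eps\to u$ in $C([0,T];V')$ and $v^\eps\rightharpoonup v$ in $L^2(0,T;V)$. In particular $\int_{\Omega_T}u^\eps(v^\eps-v)\to0$.

For $\zeta\in L^2(0,T)$, the functions $\int_0^T\zeta(v^\eps-v)\,dt$ tend to zero weakly in $V$, hence strongly in $L^2(\Omega)$. Since $\chi^\eps$ does not depend on $t$, it follows that $\chi^\eps(v^\eps-v)\rightharpoonup0$ in $L^2(\Omega_T)$. Thus $\int_{\Omega_T}b(\chi^\eps,v)(v^\eps-v)\to0$, and (\ref{const}) gives
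\[
\int_{\Omega_T}\big(b(\chi^\eps,v^\eps)-b(\chi^\eps,v)\big)(v^\eps-v)\to0 .
\]
By strict monotonicity, $v^\eps\to v$ in measure and so in $L^2$. Now (\ref{limit}) and (\ref{conv}) follow from (\ref{const}). The constraints on $v$ follow from Lemma \ref{lem:absorb}(a), because (b) forces $\theta=1$ on $\{u_0>s_2\}$ and $\theta=0$ on $\{u_0<s_1\}$. By uniqueness, no subsequence is needed.
\end{proof}

\subsection{Layer lemma}
On $\R^d$ let
\[
K=(I-\Delta)^{-1},\qquad L=I-K=-K\Delta .
\]
The operator $K$ is convolution with a probability density $k\in L^{2d/(2d-1)}$ such that $\int e^{|y|/2}k\,dy<\infty$. The symbol of $L$ is $\lambda(\xi)=|\xi|^2/(1+|\xi|^2)$. By its power series, $e^{\tau L}$ is convolution with a measure $\mathsf m_\tau$ such that
\begin{equation}\label{tail}
\int e^{|y|/2}\,d|\mathsf m_\tau|\le e^{C\tau}\qquad(\tau\ge0).
\end{equation}
We also have the sharp bound
\begin{equation}\label{semigroup}
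\|e^{\tau L}\varphi\|\le Ce^\tau\|\varphi\|\qquad(\tau\ge0).
\end{equation}
To see this, recall that $(z-\Delta)^{-1}$ has norm at most $C/|z|$ on $L^\infty$ for $|\arg z|\le3\pi/4$. Hence $z(z+K)^{-1}=I-z^{-1}(1+z^{-1}-\Delta)^{-1}$ is uniformly bounded in that sector. So $e^{-\tau K}$ is a bounded analytic semigroup.

Put
\[
\rho=e^{-(\log\ell)^2},\qquad\cB_i=\{y\in\R^d\,|\,|y|\le i\ell^2\},\qquad k_h=h^{-d}k(\cdot/h).
\]
For any fixed $c,C>0$ we have $h^c\ll\rho^2\ll\rho\ll\ell^{-C}$ as $h\to0$.

\begin{defn}\label{def:seed}
Let $u^\eps_0\to u_0$ uniformly. These data \emph{carry the seed $\mu$ at $x\in\Omega$} if there are $\nu>0$ and $\kappa\in(0,\frac12]$ such that, for all small $h$:
\begin{itemize}
\item[(S1)] $u_0^\eps(x+hy)=f_h(x+hy)+r_h(y)$ for $y\in\cB_5$. Here the family $f_h$ is bounded in $C^\infty(\bar\Omega)$, $f_h(x)=u_0(x)+O(h^\kappa)$, and $r_h\in L^\infty(\R^d)$ satisfies $\|r_h\|\le h^\nu\ell^C$.
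\item[(S2)] At the time $\tau_h$ defined by $h^\nu e^{\tau_h}=\rho$,
\[
e^{\tau_hL}r_h=\eta_h\big(G_h+O(1/\ell)\big)\quad\mbox{on }\cB_4,
\]
where $G_h\in L^\infty(\R^d)$ and $\eta_h$ is a number in $[\ell^{-C}\rho,\ell^C\rho]$.
\item[(S3)] $\|G_h\|\le2\log\ell$, and for every $1$-Lipschitz $\psi\colon\R\to\R$,
\[
\Big|K[\psi(G_h)]-\int\psi\,d\mu\Big|\le\ell^{-\kappa}\quad\mbox{on }\cB_4 .
\]
\end{itemize}
\end{defn}

\begin{lem}[\bf Layer Lemma]\label{lem:layer}
Suppose that the data carry the seed $\mu$ at $x$, and that $m=u_0(x)\in(s_1,s_2)$. Then
\[
\liminf_{\eps\to0}\,(k_h*\one_{E^\pm_\eps})(x)\ge\mu\{z\,|\,\pm(z-z_*(m,\mu))>0\}.
\]
\end{lem}

The proof is postponed to Section \ref{sec:layer}. Points in the forward phases are simpler. By Lemma \ref{lem:absorb}(b),
\begin{equation}\label{stablepts}
(k_h*\one_{E^+_\eps})(x)\to1\ \mbox{ if }u_0(x)>s_2,\qquad(k_h*\one_{E^-_\eps})(x)\to1\ \mbox{ if }u_0(x)<s_1 .
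\end{equation}
To pass from points to cubes, note that $k_h*\one_Q\to\one_Q$ in $L^1$. Fatou's lemma then gives
\begin{equation}\label{fatou}
\liminf|E_\eps^\pm\cap Q|\ge\int_Q\liminf\,(k_h*\one_{E^\pm_\eps})\,dx .
\end{equation}

\section{Proof of Theorem \ref{thm:as}}\label{sec:random}

\subsection{Random data carry the Gaussian seed}

\begin{pro}\label{pro:seed}
Fix $x\in\Omega$. Almost surely, the data of Theorem \ref{thm:as} carry the seed $\cN$ at $x$, with $\nu=\beta+2\gamma$, and $g$ is not $C^\infty$ in any neighborhood of $x$.
\end{pro}

\begin{proof}
Constants may depend on the sample in Steps 1 and 2. They are deterministic in Steps 3--5.

\smallskip\noindent\textbf{Step 1: condition (S1).}
Let $g_n$ be the part of (\ref{series}) with $2^{n-1}\le|j|<2^n$. Almost surely $\|g_n\|\le C\sqrt n\,2^{-n\beta}$ for all $n\ge1$. This is the Salem--Zygmund bound \cite[Chapter 6]{Ka}. It follows from the subgaussian tail at $C2^{nd}$ grid points and Bernstein's inequality. The latter also gives $\|\nabla^ig_n\|\le C\sqrt n\,2^{n(i-\beta)}$.

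Let $\Pi$ be the Taylor polynomial of $g$ at $x$ of degree $\lceil\beta\rceil-1$. Apply Taylor's formula to the blocks with $2^n\le1/\delta$, and estimate the other blocks term by term. This gives
\[
|g-\Pi|\le C\delta^\beta(\log\delta)^2\quad\mbox{within distance $\delta\le1/2$ of $x$.}
\]
Put $R(y)=\eps^\gamma(g-\Pi)(x+hy)$, so that $|R|\le h^\nu\ell^C$ on $\cB_5$. Then (S1) holds, for small $\kappa$, with
\[
f_h=f+\eps^\gamma\phi\Pi,\qquad r_h(y)=\phi(x+hy)R(y)\one_{\cB_5}(y).
\]

\smallskip\noindent\textbf{Step 2: the linear evolution.}
By (\ref{semigroup}), replacing $\phi(x+hy)$ by $\phi(x)$ changes $e^{\tau_hL}r_h$ by $O(h\ell^C)$. The function $R$ has polynomial growth. So, by (\ref{tail}), removing the factor $\one_{\cB_5}$ causes an error $O(e^{C\ell-\ell^2/4})$ on $\cB_4$. On polynomials $L$ acts as the finite sum $-\Delta-\Delta^2-\cdots$. Hence $(e^{\tau_hL}-I)[\Pi(x+h\,\cdot)]=O(h^2\ell^C)$ on $\cB_4$. Altogether,
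\begin{equation}\label{Gamma}
e^{\tau_hL}r_h=\phi(x)\Gamma_h+O(h^c)\quad\mbox{on }\cB_4,
\end{equation}
where
\[
\Gamma_h=\eps^\gamma(e^{\tau_hL}-I)[g(x+h\,\cdot)]=\sum_jb_j\,\xi_j(x+h\,\cdot),\qquad b_j=\eps^\gamma c_j\big(e^{\tau_h\lambda(hj)}-1\big).
\]

\smallskip\noindent\textbf{Step 3: the coefficients.}
For $|hj|\ge1$ we have
\[
b_j^2\asymp\rho^2h^d\,|hj|^{-d-2\beta}\exp\Big(-\frac{2\tau_h}{1+|hj|^2}\Big).
\]
Since $\tau_h\asymp\ell$, this is at most $C\rho^2h^d(\sqrt\ell+|hj|)^{-d-2\beta}$. It is comparable to that quantity when $|hj|\ge\sqrt\ell$.

The frequencies $h^{1/4}\le|hj|<1$ contribute at most $Ch^{4\gamma}e^{\tau_h}h^{3\beta/2}\le Ch^{\beta/2}$ to $\sum b_j^2$, because $\lambda\le1/2$ there. The frequencies $|hj|<h^{1/4}$ contribute at most $C\ell^2h$. Thus $\varsigma^2:=\sum b_j^2\asymp\rho^2\ell^{-\beta}$. Let $a_j=b_j/\varsigma$ and $\alpha=\frac12\min\{\beta,1\}$. Then
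\begin{equation}\label{aj}
\begin{gathered}
\sum_j a_j^2=1,\qquad\sum_{|hj|<1}a_j^2\le h^c,\\
\max_{|hj|\ge1}a_j^2\le Ch^d\ell^{-d/2},\qquad\sum_j a_j^2|hj|^{2\alpha}\le C\ell^\alpha .
\end{gathered}
\end{equation}
Define
\[
G(y,\ell)=\sum_ja_j\,\xi_j(x+hy),\qquad G_h=G(\cdot,\ell)\one_{\cB_5},\qquad\eta_h=\phi(x)\varsigma .
\]
Then (\ref{Gamma}) gives (S2).

\smallskip\noindent\textbf{Step 4: reduction to finitely many values of $(y,\ell)$.}
For a large integer $n$ let $\mathcal Z_n=\{|y|\le6n^2\}\times[n,n+1]$. For $j\ne0$, the quantity $t=\tau_h\lambda(hj)$ satisfies $|\partial_\ell t|\le Ct$ and $te^t/(e^t-1)\le1+t\le C\ell$. Hence $|\partial_\ell b_j|\le C\ell b_j$, and so $|\partial_\ell a_j|\le C\ell a_j$. Together with the last bound in (\ref{aj}), this shows that the increments of $G$ on $\mathcal Z_n$ are subgaussian with parameter at most
\[
n^C\big(|y-\tilde y|+|\ell-\tilde\ell|\big)^\alpha .
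\]
By Kolmogorov's continuity theorem, the $C^{\alpha/2}(\mathcal Z_n)$ seminorm of $G$ has expectation at most $n^C$. By Markov's inequality and the Borel--Cantelli lemma, it is almost surely at most $n^{C+2}$ for large $n$.

We can therefore fix a deterministic grid of $n^C$ points in $\mathcal Z_n$ such that, almost surely for large $n$, $G$ varies by at most $1/n$ over distances up to the diameter of a grid cell. At each grid point, $\mathbb P(|G|>\log n)\le2e^{-c(\log n)^2}$. So almost surely $|G|\le2\log n$ on $\mathcal Z_n$ for large $n$. This is the first part of (S3).

\smallskip\noindent\textbf{Step 5: the law of large numbers.}
Fix a grid point $(y,\ell)$ and a function $\psi$ with $|\psi'|\le1$ and $|\psi''|+|\psi'''|\le n$. Put
\[
\Xi=\int_{|y'|\le n}k(y')\Big(\psi\big(G(y-y',\ell)\big)-\int\psi\,d\cN\Big)dy' .
\]
We claim that
\begin{equation}\label{conc}
\mathbb P\big(|\Xi|>2n^{-1/8}\big)\le Ce^{-cn^{1/4}} .
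\end{equation}
Assume first that $X_j,Y_j$ are Gaussian, so that $\mathbb E\,\Xi=0$. Adding a unit vector of $l^2$ to the sequence $(X_j,Y_j)$ changes $G(\cdot,\ell)$ by $\varphi_1+\varphi_2$, where $\varphi_1$ collects the terms with $|hj|<1$. By (\ref{aj}), $\|\varphi_1\|\le h^c$ and $\|\varphi_2\|\le1$. By (\ref{aj}) and Parseval's identity, the $L^2$ norm of $\varphi_2$ over a period cell, of side $2\pi/h$, is at most $C\ell^{-d/4}$. Its $L^{2d}$ norm over the cell is then at most $C\ell^{-1/4}$. Since $k\in L^{2d/(2d-1)}$, the function $\Xi$ is Lipschitz in $(X_j,Y_j)$ with constant $Cn^{-1/4}$. Gaussian concentration gives
\[
\mathbb P(|\Xi|>n^{-1/8})\le2e^{-cn^{1/4}} .
\]

For general coefficients we use Lindeberg's replacement method. Let $\Upsilon\colon\R\to[0,1]$ be smooth, with $\Upsilon=0$ on $[-1,1]$ and $\Upsilon=1$ outside $[-2,2]$. The third derivative of $\Upsilon(n^{1/8}\Xi)$ with respect to $X_j$ or $Y_j$ is bounded by $n^Ca_j^3$. Replace the variables by Gaussian ones, one at a time. The first two moments agree, so $\mathbb E\,\Upsilon(n^{1/8}\Xi)$ changes in total by at most
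\[
n^C\sum_j a_j^3\le n^C\max_j a_j\le Ce^{-cn}.
\]
This proves (\ref{conc}). (Both arguments are applied to finite partial sums, and pass to the limit in $L^2(\mathbb P)$.)

In (S3) we may assume that $\psi(0)=0$. At the cost of an error $O(1/n)$, we may also assume that $\psi$ is constant on each side of $[-2\log n,2\log n]$ and restrict $k$ to $|y'|\le n$. Such functions $\psi$ are approximated uniformly, within $Cn^{-1/8}$, by a family of $\exp(Cn^{1/8}\log n)$ piecewise linear $1$-Lipschitz functions. After mollification at scale $n^{-1/8}$, estimate (\ref{conc}) applies to each member of the family. The sum of the probabilities over the family, over the grid and over $n$ is finite. The Borel--Cantelli lemma and Step 4 now give (S3) for any $\kappa\le1/9$.

Finally, suppose that $g$ is $C^\infty$ near $x$. Taking $\Pi$ of higher degree, we get $|R|\le h^{\nu+1}$ on $\cB_5$. Step 2 and (\ref{semigroup}) then give $\Gamma_h=O(h^c)$ on $\cB_4$. So $G_h\to0$ uniformly there, which contradicts (S3).
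\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:as}}
We first check that $|\{u_0=s_1\}\cup\{u_0=s_2\}|=0$ almost surely when $\gamma=0$. The variables $\xi_j(x)$ have variance one and bounded fourth moments, so their atoms have mass at most $1-c$. By L\'evy's theorem \cite{Le}, a convergent series of independent variables has no atoms if the product of the masses of their largest atoms is zero. Thus $g(x)$ has no atoms, and Fubini's theorem gives the assertion.

The events used in Proposition \ref{pro:seed} are jointly measurable in $x$ and the sample. By Fubini's theorem again, almost surely the data carry the seed $\cN$ at almost every $x$. For such a sample, Lemma \ref{lem:layer}, (\ref{stablepts}) and (\ref{fatou}) give (\ref{fractions}) with $\theta=\Theta(u_0)$, along every sequence $\eps\to0$. Proposition \ref{pro:macro} completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:1d}}
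We have $U^\eps=U_0+\int_0^tv^\eps_x\,dt$ and $U^\eps_x=u^\eps$. Thus $U^\eps_x$ is bounded in $L^\infty$ and $U^\eps_t$ is bounded in $L^2$, and the family is equicontinuous. By Theorem \ref{thm:as} it converges uniformly to a function $U$ with $U_x=u$ and $U_t=v_x$. The formula for the quotient is (\ref{limit}).

Suppose that $U_t=(\sigma(U_x))_x$ and that $O=\{s_1<u_0<s_2\}$ is not empty. Then $\sigma(u)-v$ depends only on $t$. It vanishes near $\partial\Omega$, where $\theta=0$, so $\sigma(u)=v$ a.e. On $O$ we have $0<\theta<1$. Hence $u\in(s_1,s_2)$ there, and
\[
u=(1-\theta)s^-(\sigma(u))+\theta s^+(\sigma(u)).
\]
The right side is decreasing in $u$, so $u$ is determined by $\theta(x)$ and does not depend on $t$. It follows that $u=u_0$ and $(\sigma(u_0))_{xx}=0$ in $O$. Then $g$ is $C^\infty$ in $O$. This has probability zero, by Proposition \ref{pro:seed} applied at the rational points. \qed

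\section{Proof of Theorem \ref{thm:baire}}\label{sec:baire}

\subsection{A density lemma}
Let $\mathcal X_0$ be the set of $u_0\in\mathcal X$ with $|\{u_0=s_1\}\cup\{u_0=s_2\}|=0$. This measure is upper semicontinuous in $u_0$. If $\phi\in\mathcal X$ is positive in $\Omega$, then $u_0+t\phi\in\mathcal X_0$ for all but countably many $t$. So $\mathcal X_0$ is residual. Let $Q_1,Q_2,\dots$ be the dyadic cubes in $\Omega$.

\begin{lem}\label{lem:density}
Let $u_0\in\mathcal X_0$, let $\theta(x)\in J(u_0(x))$ a.e., and let $n\ge1$. Every neighborhood of $u_0$ in $\mathcal X$ contains a datum for which, for some $\eps<1/n$,
\[
|E^\pm_\eps\cap Q_j|>\int_{Q_j}\theta^\pm-\frac1n\qquad(j=1,\dots,n).
\]
\end{lem}

\begin{proof}
For $m\in(s_1,s_2)$ and $\vartheta\in J(m)$, let $\mu_\vartheta=(1-\vartheta)\delta_{-\vartheta}+\vartheta\delta_{1-\vartheta}$. The solution of (\ref{mf}) has mean zero, so $W(z,\tau)=zD(\tau)$ at both atoms, where
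\[
aD'=H(D),\qquad D>0,\qquad D(-\infty)=0 .
\]
By the definition of $J(m)$, $D$ eventually exceeds $D_0$. Hence
\begin{equation}\label{twoatoms}
-\vartheta<z_*(m,\mu_\vartheta)<1-\vartheta .
\end{equation}

Let $\delta>0$. Apply Vitali's covering theorem at the Lebesgue points of $\theta$, using that the condition $\vartheta\in J(m)$ is open. We obtain finitely many disjoint closed balls $O_i\subset\Omega$ that fill $\{s_1<u_0<s_2\}$ up to measure $\delta$, and numbers $\vartheta_i\in(0,1)$, such that
\[
\vartheta_i\in J(u_0(x))\ \mbox{ for }x\in O_i,\qquad\sum_i\int_{O_i}|\theta-\vartheta_i|<\delta .
\]
Choose a smooth $f$ in the interior of the given neighborhood and uniformly close to $u_0$. Then $\vartheta_i\in J(f(x))$ on $O_i$. Moreover $\{f>s_2\}$ and $\{f<s_1\}$ contain the corresponding sets for $u_0$, up to measure $\delta$.

Let $\phi_i\in C_c^\infty(\Omega)$ have disjoint supports and equal $1$ near $O_i$. Take a $1$-periodic step function with distribution $\mu_{\vartheta_i}$, and let $\Psi_i$ be its mollification at scale $1/\ell$. Put
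\[
u_0^\eps(x)=f(x)+h^\nu\sum_i\phi_i(x)\,\Psi_i(\ell x_1/h).
\]
The derivatives of $u_0^\eps-f$ of order less than $\nu$ tend to zero uniformly. So if $\nu$ is fixed large enough, $u_0^\eps$ lies in the given neighborhood for all small $\eps$.

These data carry the seed $\mu_{\vartheta_i}$ at each $x\in O_i$. Indeed, take
\[
f_h=f,\qquad G_h(y)=\Psi_i(\ell x_1/h+\ell y_1),\qquad r_h=h^\nu G_h,\qquad\eta_h=\rho .
\]
A function $\varphi(y_1)$ with period $1/\ell$ and mean zero is the Laplacian of a function bounded by $\ell^{-2}\|\varphi\|$. Therefore $\|K\varphi\|\le2\ell^{-2}\|\varphi\|$. With (\ref{semigroup}) this gives
\[
e^{-\tau_hK}G_h-G_h=-\int_0^{\tau_h}e^{-\tau K}KG_h\,d\tau=O(1/\ell),
\]
which is (S2). It also gives (S3), since the mean of $\psi(G_h)$ is $\int\psi\,d\mu_{\vartheta_i}+O(1/\ell)$.

Lemma \ref{lem:layer}, together with (\ref{twoatoms}), (\ref{stablepts}) and (\ref{fatou}), now gives
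\[
\liminf|E_\eps^\pm\cap Q_j|\ge\int_{Q_j}\theta^\pm-3\delta .
\]
It remains to take $3\delta<1/n$.
\end{proof}

\subsection{Baire's category argument}
For $n\ge1$ and rational numbers $q_1^\pm,\dots,q_n^\pm$, let $\mathcal O$ be the set of data for which there is $\eps<1/n$ with
\[
|E^\pm_\eps\cap Q_j|>q_j^\pm\qquad(j=1,\dots,n).
\]
For fixed $\eps$ these measures are lower semicontinuous in the datum. So $\mathcal O$ is open and $\partial\mathcal O$ is nowhere dense. Let $\mathcal R$ be $\mathcal X_0$ with these countably many boundaries removed.

Let $u_0\in\mathcal R$, and let $\theta$ be as in the theorem. For each $n$ choose the $q_j^\pm$ so that $1/n<\int_{Q_j}\theta^\pm-q_j^\pm<2/n$. By Lemma \ref{lem:density}, $u_0\in\overline{\mathcal O}$, and hence $u_0\in\mathcal O$. This provides $\eps_n<1/n$ such that (\ref{fractions}) holds for the fixed datum $u_0$. Proposition \ref{pro:macro} gives the first assertion.

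Now let $u_0$ take a value in $(s_1,s_2)$. There are a ball $O\subset\subset\Omega$ and an open interval of numbers that belong to $J(u_0(x))$ for all $x\in O$. Fix $\theta$ outside $O$, and let it be any of these numbers on $O$. Suppose that two such gauges $\theta,\tilde\theta$ give the same $u$ on $\Omega_T$. Then $\nabla(v-\tilde v)=0$. By (\ref{limit}), $v=\tilde v$ outside $O$, and so everywhere. Thus $(\theta-\tilde\theta)(s^+(v)-s^-(v))=0$ on $O$, and $\theta=\tilde\theta$. The weak limits are therefore all distinct. \qed

\section{Two technical lemmas}\label{sec:tech}

Fix $m\in(s_1,s_2)$. Both lemmas compare two Lipschitz curves $W_1,W_2\colon[\tau_0,\tau_1]\to L^\infty(\R^d)$ that satisfy
\[
\partial_\tau W_i=LF(W_i)+R_i\qquad(i=1,2).
\]

\begin{lem}[Stability]\label{lem:stab}
Put $\mathcal I=\int_{\tau_0}^{\tau_1}\min\{1,\|W_2\|\}\,d\tau$ and
\[
\mathcal E=e^{\tau_1-\tau_0}\|(W_1-W_2)(\tau_0)\|+\int_{\tau_0}^{\tau_1}e^{\tau_1-\tau}\|R_1-R_2\|\,d\tau .
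\]
There is $C_1\ge1$, depending only on $F$ and $d$, such that if $C_1e^{C_1\mathcal I}\mathcal E\le1$, then $\|W_1-W_2\|\le C_1e^{C_1\mathcal I}\mathcal E$ on $[\tau_0,\tau_1]$.
\end{lem}

\begin{proof}
Let $\omega(\tau)=e^{\tau_1-\tau}\|W_1-W_2\|$. Duhamel's formula, (\ref{semigroup}) and (\ref{N}) give
\[
\omega(\tau)\le C\mathcal E+C\int_{\tau_0}^\tau\min\{1,2\|W_2\|+e^{t-\tau_1}\omega\}\,\omega\,dt .
\]
As long as $\omega\le2$, the integral of the minimum is at most $2\mathcal I+2$. Gronwall's lemma then gives $\omega\le C_1e^{C_1\mathcal I}\mathcal E\le1$. By continuity this holds up to $\tau_1$.
\end{proof}

We call a quantity \emph{negligible} if it is $O(h^n)$ for every $n$, uniformly in the other variables.

\begin{lem}[Locality]\label{lem:local}
Let $\tau_1-\tau_0\le C\ell$ and $\|W_1\|+\|W_2\|\le C$, and let $i\ge2$. Suppose that on $\cB_i$ the difference $R_1-R_2$ is negligible and $W_1(\tau_0)=W_2(\tau_0)$. Then $W_1-W_2$ is negligible on $\cB_{i-1}\times[\tau_0,\tau_1]$.
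\end{lem}

\begin{proof}
Let $\chi(y)=\exp(-\frac12\mathrm{dist}(y,\cB_{i-1}))$. Since $\chi(y)\le e^{|y-y'|/2}\chi(y')$, we have $\|\chi L\varphi\|\le C\|\chi\varphi\|$. Put $\omega=\|\chi(W_1-W_2)\|$. Inside $\cB_i$ we use the equations, and outside it we use $\chi\le e^{-\ell^2/2}$. This gives
\[
\omega(\tau)\le C_nh^n+C\int_{\tau_0}^\tau\omega\,dt\quad\mbox{for every }n,
\]
with $C$ independent of $n$. Gronwall's lemma costs a factor $e^{C\ell}=h^{-C}$.
\end{proof}

\section{Proof of the layer lemma}\label{sec:layer}

We now prove Lemma \ref{lem:layer}.

\smallskip\noindent\textbf{Step 1: rescaling.}
Put
\[
w(y,\tau)=u^\eps(x+hy,\eps\tau/a)-m
\]
if $x+hy\in\Omega$, and $w=0$ otherwise. By (\ref{ode}), the function $\varphi=v^\eps(x+h\,\cdot,\eps\tau/a)-K\sigma(m+w)$ is a bounded solution of $\Delta\varphi=\varphi$ in a ball of radius $c/h$. Comparison with multiples of $\sum_i\cosh y_i$ shows that it is negligible on $\cB_5$. Hence
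\begin{equation}\label{weq}
\partial_\tau w-LF(w)\quad\mbox{is negligible on }\cB_5 .
\end{equation}

\smallskip\noindent\textbf{Step 2: the smooth part of the datum.}
The function $f_h-m$ may be far larger than $r_h$. We show that it does not trigger the instability. Let $\chi\in C_c^\infty(\R^d)$ equal $1$ near $0$, and put
\[
P_0(y)=\chi(\sqrt h\,y)\big(f_h(x+hy)-m\big),\qquad P_{n+1}(\tau)=P_0+\int_0^\tau LF(P_n)\,dt .
\]
Let $|\cdot|_i$ denote the $C^i(\R^d)$ norm in the variable $\sqrt h\,y$. By (S1), $|P_0|_i\le C_ih^\kappa$. Since $L=-K\Delta$, we have $|L\varphi|_i\le Ch|\varphi|_{i+2}$. Also $F$ is smooth near $0$ and $F(0)=0$. Induction on $n$ therefore gives, for $\tau\le\tau_h$ and small $h$,
\[
|P_n|_i\le C_{n,i}h^\kappa,\qquad|P_{n+1}-P_n|_i\le C_{n,i}(h\ell)^{n+1}.
\]
Fix $n>\nu+1$ and put $P=P_{n+1}$. On $[0,\tau_h]$ we have
\begin{equation}\label{P}
\|P\|\le Ch^\kappa,\qquad\|\partial_\tau P-LF(P)\|\le h^{\nu+1}.
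\end{equation}
Moreover $P(0)+r_h=w(0)$ on $\cB_5$.

\smallskip\noindent\textbf{Step 3: the linear stage.}
Let $Z=e^{\tau L}r_h$. By (\ref{semigroup}), $\|Z\|\le\ell^C\rho\,e^{\tau-\tau_h}$. Take $W_2=P+Z$. Its residual is
\[
R_2=\partial_\tau P-LF(P)-L\big(N(P+Z)-N(P)\big).
\]
By (\ref{N}) and (\ref{P}), $\|R_2\|\le h^{\nu+1}+C(h^\kappa+\|Z\|)\|Z\|$.

Let $W_1$ be the solution with $R_1=0$ and $W_1(0)=W_2(0)$. In Lemma \ref{lem:stab} on $[0,\tau_h]$ we have $\mathcal I\le1$ and
\[
\mathcal E\le h+\ell^C\rho(h^\kappa+\rho)\le\ell^C\rho^2 .
\]
Thus $\|W_1-W_2\|\le\ell^C\rho^2$. By (\ref{weq}) and Lemma \ref{lem:local}, $w-W_1$ is negligible on $\cB_4$. Since $h^\kappa+\ell^C\rho^2\ll\eta_h/\ell$, condition (S2) yields
\begin{equation}\label{handover}
w(\cdot,\tau_h)=\eta_h\big(G_h+O(1/\ell)\big)\quad\mbox{on }\cB_4 .
\end{equation}

\smallskip\noindent\textbf{Step 4: the nonlinear stage.}
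Shift the time variable so that $\tau_h$ becomes $\tau_0:=\log\eta_h$. Then $|\tau_0|\le C(\log\ell)^2$. Fix $S>0$; constants may now depend on $S$. Put $M=2\log\ell$. With the solution $W$ of (\ref{mf}), take
\[
W_2(y,\tau)=W(G_h(y),\tau),\qquad\tau_0\le\tau\le S .
\]
Its residual is
\[
R_2=K\big[F(W(G_h,\tau))\big]-\int F(W(z,\tau))\,\mu(dz).
\]
Let $\psi$ equal $F(W(\cdot,\tau))$ on $[-M,M]$, and extend it continuously by constants. By (\ref{Wbounds}), $\psi$ has Lipschitz constant $CM^Ce^\tau$, and
\[
\int|\psi-F(W(\cdot,\tau))|\,d\mu\le Ce^\tau\int_{|z|>M}|z|^C\,d\mu\le Ce^\tau/\ell .
\]
So (S3) gives
\[
|R_2|\le CM^C\ell^{-\kappa}e^\tau\quad\mbox{on }\cB_4 .
\]
By (\ref{Wbounds}) and (\ref{handover}), we also have $|w-W_2|\le Ce^{\tau_0}/\ell$ on $\cB_4$ at time $\tau_0$.

Now let $W_1$ be the solution with $R_1=0$ on $\cB_4$ and $R_1=R_2$ elsewhere. As its value at $\tau_0$ take $w$ on $\cB_4$ and $W_2$ elsewhere. We apply Lemma \ref{lem:stab} on $[\tau_0,S]$. Since $\|W_2\|\le CM^Ce^\tau$, we have
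\[
\mathcal I\le C\log M,\qquad\mathcal E\le CM^C\ell^{-\kappa}(\log\ell)^2 .
\]
The instability thus costs only a power of $\log\ell$, while (S3) gains a power of $\ell$:
\[
\|W_1-W_2\|\le(\log\ell)^C\ell^{-\kappa}\to0 .
\]
By (\ref{weq}) and Lemma \ref{lem:local}, $w-W_1$ is negligible on $\cB_3$. We conclude that
\begin{equation}\label{profile}
\sup_{y\in\cB_3}\big|w(y,S)-W(G_h(y),S)\big|\to0 .
\end{equation}

\smallskip\noindent\textbf{Step 5: the volume fractions.}
The shifted time $S$ corresponds to an original time $t=O(\eps\ell)$. For small $\eps$ we have $t<t_\eps<T_*$, and so $E^\pm(t)\subset E^\pm_\eps$ by Lemma \ref{lem:absorb}(b).

By (S3) at $y=0$, the law of $G_h$ under the probability measure $k(y)\,dy$ converges weakly to $\mu$. The mass of this measure outside $\cB_3$ tends to zero. By (\ref{profile}), the law of $w(\cdot,S)$ therefore converges to the law of $W(\cdot,S)$ under $\mu$. Since $(s_2,\infty)$ and $(-\infty,s_1)$ are open, it follows that
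\[
\begin{split}
\liminf_{\eps\to0}\,(k_h*\one_{E_\eps^+})(x)&\ge\mu\{z\,|\,m+W(z,S)>s_2\},\\
\liminf_{\eps\to0}\,(k_h*\one_{E_\eps^-})(x)&\ge\mu\{z\,|\,m+W(z,S)<s_1\}.
\end{split}
\]
As $S\to\infty$, the sets on the right increase to $(z_*,\infty)$ and $(-\infty,z_*)$. This proves Lemma \ref{lem:layer}, and with it Theorems \ref{thm:as} and \ref{thm:baire}. \qed

\end{document}
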